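\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Exp}{E}
\DeclareMathOperator{\Prob}{Pr}
\DeclareMathOperator{\arccosh}{arccosh}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\dL}{\mathfrak d}
\newcommand{\ai}{\mathfrak a}
\newcommand{\cN}{\mathcal N}
\newcommand{\lat}{\mathrm{lat}}

\begin{document}

\title{{\bf The asymptotics of the rows and columns of\\ $\beta$-Plancherel Young diagrams}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, for every $\beta>0$, the limiting joint distribution of the
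longest rows and columns of a random Young diagram of size $n$, weighted by
the $\beta$-th power of its number of standard tableaux. Centered at
$2\sqrt n$ and scaled by $n^{1/6}$, the rows and the columns converge to two
independent copies of the Airy$_\beta$ point process, and all joint moments
converge. This proves a conjecture of Baik and Rains, who treated the first
two rows for $\beta=1$, the case of random involutions. We also show that the
whole diagram lies within $O(\log^4n)$ boxes of its limit shape. The proof
uses neither determinantal formulae nor loop equations. It combines the
maximum principle for a logarithmic potential with a monotone comparison to
the Gaussian $\beta$-ensemble.
\end{abstract}

\section{Introduction}

\subsection*{$\beta$-Plancherel measure}

The analogy between large Young diagrams and the spectra of random matrices
goes back at least to Regev \cite{Re}. Write $Y_n$ for the set of partitions
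$\lambda=(\lambda_1\ge\lambda_2\ge\cdots)$ of $n$, $\lambda^t$ for the
transpose of $\lambda$, and $d_\lambda$ for the number of standard tableaux
of shape $\lambda$. Regev found that, when the number of rows is bounded, the
growth of $\sum d_\lambda^\beta$ is governed by the partition function of a
Coulomb gas on the line at inverse temperature $\beta$. This led Baik and
Rains \cite{BR,BR2} to introduce the \emph{$\beta$-Plancherel measure}
\begin{equation}\label{e-M}
  M_n^\beta(\lambda):=\frac{d_\lambda^\beta}{\sum_{\mu\in Y_n}d_\mu^\beta},
  \qquad \lambda\in Y_n .
\end{equation}

Two values of $\beta$ are exactly solvable. For $\beta=2$, the Plancherel
measure, the limit shape was found in \cite{LS,VK}. Baik, Deift and Johansson
\cite{BDJ} proved that $(\lambda_1-2\sqrt n)/n^{1/6}$ has in the limit the
Tracy--Widom distribution of the largest GUE eigenvalue \cite{TW1}, and this
was extended to any fixed number of rows in \cite{Ok,BOO,Jo2}. For $\beta=1$,
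Baik and Rains \cite[Theorems 3.4 and 3.6]{BR} proved that each of the first
two rows converges, in distribution and in moments, to the corresponding GOE
limit \cite{TW2}. Forrester, Nagao and Rains \cite{FNR} then computed the
joint limit of any fixed number of rows for involutions with a prescribed
number of fixed points. For general $\beta>0$, Han and Xiong
\cite[Section 7]{HX} recently showed that the limit shape is the same as for
$\beta=2$. A limit shape does not determine even the leading term of
$\lambda_1$, and we know of no earlier result on the fluctuations of the rows
for any $\beta>0$ other than $1$ and $2$.

In the introduction of \cite{BR} (see also \cite[Section 4.2]{BR2}), Baik and
Rains conjectured that for every $\beta>0$ the rows behave like the largest
particles of the Coulomb gas with quadratic potential at inverse temperature
$\beta$. The main purpose of this paper is to prove this conjecture. In
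particular we show (Theorems \ref{thm-main} and \ref{thm-mom}) that
\begin{equation}\label{e-intro}
  \lim_{n\to\infty}M_n^\beta\biggl(\frac{\lambda_1-2\sqrt n}{n^{1/6}}\le x,\
  \frac{\lambda^t_1-2\sqrt n}{n^{1/6}}\le y\biggr)=F_\beta(x)F_\beta(y),
  \qquad \beta>0,
\end{equation}
where $F_\beta$ is the general $\beta$ Tracy--Widom distribution of
Ram\'{\i}rez, Rider and Vir\'ag \cite{RRV}. The result holds jointly for any
fixed number of rows and columns, with convergence of all moments. It follows
from a comparison with the Gaussian $\beta$-ensemble which has a polynomially
small error and allows polynomially many rows (Theorem \ref{thm-comp}).

\subsection*{Random involutions and permutations}

For integer $\beta$, $M_n^\beta$ is the law of the common shape of a uniformly
chosen $\beta$-tuple of standard tableaux of equal shape. The
Robinson--Schensted correspondence \cite{Sc} identifies single tableaux with
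involutions and pairs with permutations; $\lambda_1$ and $\lambda_1^t$ become
the lengths of the longest increasing and decreasing subsequences. For
$\beta=1$, \eqref{e-intro} therefore says that these two lengths are
asymptotically independent for a random involution. For $\beta=4$ it says
that if two independent uniform permutations are conditioned to have the same
shape, then their longest increasing subsequences have GSE fluctuations. We
do not consider here the signed involutions, or the constraints on fixed
points, which are also studied in \cite{BR}.

\subsection*{Lattice Coulomb gases}

In the coordinates $\lambda_j-j$, the measure \eqref{e-M} is a gas on the
integer lattice with interaction $\prod|x_i-x_j|^\beta$. It differs from the
discrete $\beta$-ensembles of Borodin, Gorin and Guionnet \cite{BGG}, whose
interaction is a ratio of Gamma functions. For those ensembles, and for the
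Jack deformation of the Plancherel measure, Guionnet and Huang \cite{GH}
proved Tracy--Widom limits when $\beta\ge1$. Their rigidity estimates rest on
discrete loop equations, and as \cite{BGG} point out, no such equations are
known for the interaction $\prod|x_i-x_j|^\beta$ with general $\beta$.

We use the strategy of Bourgade, Erd\H{o}s and Yau \cite{BEY}, brought to the
lattice in \cite{GH}: prove that the particles are rigid, freeze all but the
first few, and show that the remaining local gas is nearly continuous and
nearly independent of the frozen particles. Three arguments make this
possible for \eqref{e-M}.

The first gives rigidity. By Markov's inequality, the weight of a typical
diagram cannot be increased much by moving one particle to an empty site. The
maximum principle turns this into a uniform bound on a logarithmic potential,
and hence on the counting function. One-particle moves were used for planar
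Coulomb gases, in the form of Lagrange polynomials, by Ameur \cite{Am} and by
Ameur and Romero \cite{AR}; see Thoma \cite{Th} for a related maximum
principle. The passage from such bounds to a discrepancy estimate is classical
in approximation theory \cite{Er,Bl}.

The second compares local gases. The ordered Coulomb gas is log-supermodular
(see \cite{KR,BKM}), so it responds monotonically to the external force. We
show that a small translation of the frozen particles outweighs all the errors
in this force. This takes the place of the dynamical argument of \cite{BEY},
and works for all $\beta>0$.

The third removes the constraint $|\lambda|=n$. Johansson's de-Poissonization
lemma \cite{Jo1}, used in \cite{BDJ,BR}, needs a monotonicity in $n$ which we
do not have for general $\beta$. We construct instead an injection between
diagrams of nearby sizes which almost preserves the weight.

The sections are arranged as follows. Section \ref{sec-dist} introduces the
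limiting distributions, and Section \ref{sec-results} states the theorems.
Section \ref{sec-Poi} contains exact formulae for the Poissonized weight.
Section \ref{sec-est} states the two main estimates. The de-Poissonization
lemmas are in Section \ref{sec-dePoi}, the local gases are compared in Section
\ref{sec-local}, and the theorems are deduced in Section \ref{sec-pf}. The
estimates of Section \ref{sec-est} are proved in Section \ref{sec-pot}.

\bigskip
\noindent{\bf Notational remarks.} The number $\beta>0$ is fixed, $n$ is large
depending on $\beta$, and
\[ N:=\lfloor\sqrt n\rfloor . \]
Unless indicated otherwise, the positive constants $C,c$ and those in
$O(\cdot)$ depend only on $\beta$. We put $\Z':=\Z+\frac12$. The sequence
obtained by adding the integer $r$ to each of $\lambda_1,\dots,\lambda_p$ is
written $\lambda+r1^p$.

\section{Limiting distribution functions}\label{sec-dist}

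We normalize the Gaussian $\beta$-ensemble $y_1>\dots>y_N$ so that its density
is proportional to
\begin{equation}\label{e-gauss}
  \prod_{i<j}(y_i-y_j)^\beta\prod_j e^{-\beta y_j^2/(4N)} ,
\end{equation}
and we set
\[
  \zeta_j:=\frac{y_j-2N}{N^{1/3}},\qquad
  \rho_G(x):=\frac{\sqrt{(4N^2-x^2)_+}}{2\pi N}.
\]
Let $G_{N,k}$ be the law of $(\zeta_1,\dots,\zeta_k)$.

\begin{defn}
Let $-\ai_1<-\ai_2<\cdots$ be the eigenvalues of the stochastic Airy operator
$-\frac{d^2}{dx^2}+x+\frac2{\sqrt\beta}b'_x$ on the half-line with Dirichlet
condition, where $b'$ is white noise \cite{RRV}. The sequence $(\ai_j)$ is the
\emph{Airy$_\beta$ point process}, and $F_\beta(x):=\Prob(\ai_1\le x)$.
\end{defn}

The function $F_\beta$ is continuous (see \cite{BKM}). For $\beta=1,2$ it is
the GOE, respectively GUE, Tracy--Widom distribution. For $\beta=4$ it is the
GSE distribution up to a rescaling of the argument.

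\begin{lem}\label{lem-gauss}
\begin{enumerate}
\item[(i)] {\rm\cite[Theorem 1.1]{RRV}} For fixed $k$, $G_{N,k}$ converges
weakly to the law of $(\ai_1,\dots,\ai_k)$.
\item[(ii)] {\rm\cite[Theorem 2.4]{BEY}} Define $\gamma_j\in[-2N,2N]$ by
$\int_{\gamma_j}^\infty\rho_G=j-1$, and let $\hat\jmath=\min(j,N+1-j)$. For
each $\epsilon>0$ there is $c=c(\epsilon,\beta)>0$ such that for large $N$,
with probability at least $1-Ne^{-N^c}$,
\[ |y_j-\gamma_j|\le N^{1/3+\epsilon}\,\hat\jmath^{\,-1/3},\qquad 1\le j\le N. \]
\item[(iii)] For fixed $j$ there are $C_j,c_j>0$ such that
$\Prob(|\zeta_j|>u)\le C_je^{-c_ju}$ for all $u\ge0$ and $N\ge j$.
\end{enumerate}
\end{lem}

\begin{proof}
Only (iii) needs an argument; for this use of log-concavity, compare
\cite{BKM}. The density \eqref{e-gauss} is log-concave on the convex set
$y_1>\dots>y_N$, so $\zeta_j$ has a log-concave density \cite{Pre}. By (i)
there is $r$ with $\Prob(|\zeta_j|\le r)\ge\frac34$ for all $N$. Borell's lemma
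\cite{Bo} then gives $\Prob(|\zeta_j|>ur)\le3^{-(u+1)/2}$ for $u\ge1$.
\end{proof}

Errors will be measured in the L\'evy distance. For probability measures
$\mu,\nu$ on $\R^k$ with joint distribution functions $F_\mu,F_\nu$, let
$\dL(\mu,\nu)$ be the infimum of the $\epsilon>0$ such that
\[
  F_\mu(s-\epsilon\mathbf 1)-\epsilon\le F_\nu(s)\le
  F_\mu(s+\epsilon\mathbf 1)+\epsilon \qquad\text{for all } s\in\R^k,
\]
where $\mathbf 1=(1,\dots,1)$. The following properties are immediate and
involve no constants depending on $k$.
\begin{enumerate}
\item[(L1)] $\dL$ is a metric, it does not increase when coordinates are
dropped, and
$\dL(\mu\otimes\tilde\mu,\nu\otimes\tilde\nu)\le\dL(\mu,\nu)+\dL(\tilde\mu,\tilde\nu)$.
\item[(L2)] If every measure in a family is within $\epsilon$ of $\nu$, then so
is every mixture of these measures.
\item[(L3)] If $U\sim\mu$, $V\sim\nu$ and
$\Prob(\|U-V\|_\infty>\epsilon)\le\epsilon$, then $\dL(\mu,\nu)\le\epsilon$. In
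particular $\dL$ is at most the total variation distance.
\end{enumerate}
Our couplings come from the following observation, valid for probability
measures on any standard Borel spaces.
\begin{enumerate}
\item[(L4)] Suppose $\mu(\mathcal G)\ge1-\epsilon$, and a map $T$ pushes
$\mu|_{\mathcal G}$ to a measure which is at most $(1+\epsilon)\nu$. Then there
are $U\sim\mu$ and $V\sim\nu$ such that $U\in\mathcal G$ and $V=TU$ with
probability at least $1-2\epsilon$.
\end{enumerate}
Indeed, place the measure $(1+\epsilon)^{-1}\mu|_{\mathcal G}$ on the graph of
$T$, and couple the remaining masses arbitrarily.

\section{Statement of results}\label{sec-results}

\subsection{Rows and columns}

For $\lambda$ distributed according to $M_n^\beta$, set
\[
  \chi_j:=\frac{\lambda_j-2\sqrt n}{n^{1/6}},\qquad
  \chi^t_j:=\frac{\lambda^t_j-2\sqrt n}{n^{1/6}} .
\]

\begin{thm}\label{thm-main}
Fix $\beta>0$ and $k\ge1$. As $n\to\infty$,
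\[
  (\chi_1,\dots,\chi_k,\chi_1^t,\dots,\chi_k^t)\longrightarrow
  (\ai_1,\dots,\ai_k,\tilde\ai_1,\dots,\tilde\ai_k)
\]
in distribution, where $(\ai_j)$ and $(\tilde\ai_j)$ are independent
Airy$_\beta$ point processes.
\end{thm}

The moments converge as well.

\begin{thm}\label{thm-mom}
For $\beta>0$ and any nonnegative integers $r_1,\dots,r_k,s_1,\dots,s_k$,
\[
  \lim_{n\to\infty}\Exp\Bigl(\prod_{j=1}^k\chi_j^{r_j}(\chi_j^t)^{s_j}\Bigr)
  =\Exp\Bigl(\prod_{j=1}^k\ai_j^{r_j}\Bigr)
   \Exp\Bigl(\prod_{j=1}^k\ai_j^{s_j}\Bigr).
\]
\end{thm}

Both theorems rest on a comparison at finite $n$. We have not tried to
optimize its exponents.

\begin{thm}\label{thm-comp}
For $\beta>0$, large $n$ and $1\le k\le n^{1/50}$, the law $\mu_{n,k}$ of
$(\chi_1,\dots,\chi_k,\chi_1^t,\dots,\chi_k^t)$ satisfies
\[ \dL(\mu_{n,k},\,G_{N,k}\otimes G_{N,k})\le Cn^{-1/400}. \]
\end{thm}

\subsection{The whole diagram}

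Define
\begin{equation}\label{e-rho}
  x_j:=\lambda_j-j+\tfrac12,\qquad
  \rho(x):=\begin{cases}1,&x\le-2N,\\
  \frac1\pi\arccos\frac x{2N},&|x|<2N,\\ 0,&x\ge2N.\end{cases}
\end{equation}

\begin{thm}\label{thm-shape}
For $\beta>0$ and large $n$, with $M_n^\beta$-probability at least
$1-e^{-c\log^3n}$,
\[
  \sup_{x\in\R}\Bigl|\#\{j:x_j>x\}-\int_x^\infty\rho\Bigr|\le C\log^4n,
  \qquad \lambda_1,\lambda_1^t\le2\sqrt n+Cn^{1/6}\log^2n .
\]
\end{thm}

\begin{rem}
In the usual rotated coordinates, the boundary of the diagram is the graph of
$x+2\#\{j:x_j>x\}$ up to a bounded error, and $x+2\int_x^\infty\rho$ is the
curve of \cite{LS,VK} dilated by $N$. So the error $o(\sqrt n)$ in the limit
shape theorem of \cite{HX} is replaced by $O(\log^4n)$.
\end{rem}

The four theorems are proved in Section \ref{sec-pf}.

\section{The Poissonized measure}\label{sec-Poi}

On the set of all partitions define
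\begin{equation}\label{e-w}
  w(\lambda):=N^{|\lambda|}\frac{d_\lambda}{|\lambda|!},\qquad
  \PP(\lambda):=\frac{w(\lambda)^\beta}{\sum_\mu w(\mu)^\beta}.
\end{equation}
For $\beta=2$ this is the Poissonized Plancherel measure, and we keep the name
for all $\beta$. Since $d_\lambda\le\sqrt{m!}$ on $Y_m$ and $|Y_m|\le2^m$, we
have $\sum_{Y_m}w^\beta\le(2(eN^2/m)^{\beta/2})^m$. So the sum in \eqref{e-w}
converges, and since $w(\emptyset)=1$,
\begin{equation}\label{e-apriori}
  \PP(|\lambda|>N^3)\le e^{-N^3}.
\end{equation}
The measure $\PP$ is invariant under transposition, and
$\PP(\,\cdot\mid Y_m)=M_m^\beta$.

We call the points $x_1>x_2>\cdots$ of \eqref{e-rho} the \emph{particles} of
$\lambda$, and the other points of $\Z'$ its \emph{holes}. The holes are the
points $-x_j^t$, where $x^t_j$ are the particles of $\lambda^t$. Moving a
particle $a$ to a hole $b$ gives a partition $\lambda^{a\to b}$ of size
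$|\lambda|+b-a$. For $p\ge0$ and $M\ge\max(p+1,\lambda_1^t)$ define the entire
function
\begin{equation}\label{e-Pi}
  \Pi_p(z):=\frac{N^z}{\Gamma(z+M+\frac12)}\prod_{p<j\le M}(z-x_j).
\end{equation}
It does not depend on $M$, because $x_{M+1}=-M-\frac12$. It is determined by
$x_{p+1},x_{p+2},\dots$, and it is positive on $(x_{p+1},\infty)$.

\begin{lem}\label{lem-alg}
\begin{enumerate}
\item[(i)] Up to a factor depending only on $p$ and $x_{p+1},x_{p+2},\dots$,
the weight $w(\lambda)$ equals
$\prod_{i<j\le p}(x_i-x_j)\prod_{i\le p}\Pi_p(x_i)$.
\item[(ii)] $(\log\Pi_p)''(z)=-\sum_{j>p}(z-x_j)^{-2}$ for $z>x_{p+1}$.
\item[(iii)] For a particle $a$ and a hole $b$,
\[ \frac{w(\lambda^{a\to b})}{w(\lambda)}=\frac{|\Pi_0(b)|}{|b-a|\,|\Pi_0'(a)|}. \]
\item[(iv)] Let $\kappa$ be the number of positive particles. Then
$|\lambda|=\sum_{j\le\kappa}(x_j+x_j^t)$ and
\[
  w(\lambda)=\frac{\prod_{i<j\le\kappa}(x_i-x_j)(x^t_i-x^t_j)}
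  {\prod_{i,j\le\kappa}(x_i+x_j^t)}
  \prod_{j\le\kappa}\frac{N^{x_j+x_j^t}}{\Gamma(x_j+\frac12)\Gamma(x_j^t+\frac12)}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
For $M\ge\lambda_1^t$, the Frobenius formula for $d_\lambda$ reads
\[
  w(\lambda)=N^{M^2/2}\prod_{i<j\le M}(x_i-x_j)
  \prod_{j\le M}\frac{N^{x_j}}{\Gamma(x_j+M+\frac12)} .
\]
Taking $M$ large gives (i) and (iii). Part (ii) follows from
$(\log\Gamma)''(z)=\sum_{k\ge0}(z+k)^{-2}$. Part (iv) is the standard formula
for $d_\lambda$ in Frobenius coordinates; see \cite[Section 2]{BOO}.
\end{proof}

\section{Asymptotics of particle configurations}\label{sec-est}

The two propositions of this section are proved in Section \ref{sec-pot}. The
first is the rigidity estimate.

\begin{prop}\label{prop-rigid}
Let $|m-N^2|\le3N$. With $M_m^\beta$-probability at least $1-e^{-\log^3N}$,
all of the following hold:
\begin{enumerate}
\item[(i)] $\sup_x|\#\{j:x_j>x\}-\int_x^\infty\rho|\le C\log^4N$;
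\item[(ii)] $x_1,x_1^t\le2N+CN^{1/3}\log^2N$;
\item[(iii)] $w(\lambda+r1^p)\le e^{C\log^3N}w(\lambda)$ whenever
$1\le p\le N$, $|r|\le N$ and $\lambda+r1^p$ is a partition.
\end{enumerate}
\end{prop}

All our scales are powers of one parameter:
\begin{equation}\label{e-scales}
  q:=\lfloor N^{1/200}\rfloor,\qquad K:=q^9,\qquad \eta:=K^{2/3}=q^6,\qquad
  J:=q^{50}.
\end{equation}
Note that $N^{-1/3}\le q^{-66}$.

It is convenient to treat the two models together. A \emph{configuration} is
either the particle sequence of a partition, or a real sequence
$x_1>\dots>x_N$, which we call a Gaussian configuration. In the Gaussian case
$\rho$ is to be replaced by $\rho_G$, and \eqref{e-Pi} by
$\Pi_p(z):=e^{-z^2/(4N)}\prod_{p<j\le N}(z-x_j)$. In both cases set
\[
  \xi_j:=\frac{x_j-2N}{N^{1/3}},\qquad
  \cN(u):=\int_{2N-N^{1/3}u}^\infty\rho,\qquad
  f_p(u):=\frac d{du}\log\Pi_p(2N+N^{1/3}u).
\]
Thus $f_p$ is the external force on each of the first $p$ particles when the
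others are frozen. For both densities, $\cN(u)=0$ for $u\le0$, and
\begin{gather}
  0\le\cN'(u)\le Cu^{1/2},\qquad u\ge0, \label{e-N1}\\
  cu^{3/2}\le\cN(u)=\tfrac2{3\pi}u^{3/2}\bigl(1+O(uN^{-2/3})\bigr),
  \qquad 0\le u\le N^{2/3}. \label{e-N2}
\end{gather}

\begin{defn}
A configuration is \emph{regular} if
\[
  \sup_x\Bigl|\#\{j:x_j>x\}-\int_x^\infty\rho\Bigr|\le q
  \qquad\text{and}\qquad \xi_1\le q^{2/3}.
\]
A partition $\lambda$ is \emph{good} if $\lambda$ and $\lambda^t$ are regular,
and $w(\lambda+r1^p)\le e^{q^2}w(\lambda)$ for all $p,r$ as in Proposition
\ref{prop-rigid} (iii).
\end{defn}

Taking $x=x_j$, we see that a regular configuration satisfies
\begin{equation}\label{e-count}
  |\cN(-\xi_j)-(j-1)|\le q\qquad\text{for all }j.
\end{equation}

\begin{cor}\label{cor-reg}
If $|m-N^2|\le3N$, then $\lambda$ is good with $M_m^\beta$-probability at
least $1-1/q$. The ensemble \eqref{e-gauss} is regular with probability at
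least $1-1/q$.
\end{cor}

\begin{proof}
For the first claim, apply Proposition \ref{prop-rigid} to $\lambda$ and
$\lambda^t$. For the second, use Lemma \ref{lem-gauss} (ii) with
$\epsilon=1/400$. It gives $\zeta_1\le N^\epsilon\le q^{2/3}$. The point
$\gamma_j$ is within $CN^{1/3}\hat\jmath^{\,2/3}$ of $\{\pm2N\}$, so
$\rho_G\le CN^{-1/3+\epsilon/2}\hat\jmath^{\,1/3}$ between $\gamma_j$ and
$y_j$. Hence $\int_{y_j}^\infty\rho_G=j+O(N^{3\epsilon/2})$ for all $j$. By
monotonicity the counting function is everywhere within
$O(N^{3\epsilon/2})=o(q)$ of $\int_x^\infty\rho_G$.
\end{proof}

The second proposition is deterministic. It says that the distant particles
exert nearly the same force in all regular configurations of both models.

\begin{prop}\label{prop-force}
Let $\alpha_j:=(3\pi j/2)^{2/3}$. There is a number $f_*$, depending only on
$N$, with $|f_*|\le Cq^{17}$, such that every regular configuration of either
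kind satisfies
\begin{align}
  |\xi_j+\alpha_j|&\le Cqj^{-1/3},\qquad 1\le j\le J, \label{e-pos}\\
  |f_J(u)-f_*|&\le Cq^{-5},\qquad\quad |u|\le4\eta. \label{e-force}
\end{align}
\end{prop}

Since $2<(3\pi/2)^{2/3}<3$, \eqref{e-pos} implies
\begin{equation}\label{e-wall}
  -3\eta\le\xi_{K+1}\le-2\eta .
\end{equation}

\section{De-Poissonization lemmas}\label{sec-dePoi}

Set $R:=q^{16}N^{1/3}$. If $|m-n|\le2R$ then $|m-N^2|\le3N$, so Corollary
\ref{cor-reg} applies. Write
\[ \Xi(\lambda):=(\xi_1,\dots,\xi_K,\xi^t_1,\dots,\xi^t_K), \]
and let $\mathcal L_m$ be the law of $\Xi$ under $M_m^\beta$.

\begin{lem}\label{lem-dePoi}
If $|m-n|\le2R$ and $|m'-n|\le2R$, then
\[
  \PP(Y_{m'})=(1+O(1/q))\,\PP(Y_m),\qquad
  \dL(\mathcal L_m,\mathcal L_{m'})\le C/q .
\]
\end{lem}

\begin{proof}
We change the size by translating all the particles above a fixed level.

\emph{Step 1: the level.} Let $D:=q^{-11}$. By \eqref{e-N1}, a regular
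partition has at most $Cq^{30}$ particles with $\xi_j>-3q^{20}$. So the points
of $[-2q^{20},-q^{20}]$ within distance $D$ of some $\xi_j$ form a set of
measure at most $Cq^{19}$. By Fubini's theorem and Corollary \ref{cor-reg},
there is a nonrandom $s$ in this interval such that the set
\[
  \mathcal G:=\{\lambda\in Y_m:\ \lambda\text{ is good, and }
  |\xi_j-s|\ge D\text{ for all }j\}
\]
has $M_m^\beta(\mathcal G)\ge1-C/q$.

\emph{Step 2: the map.} For $\lambda\in\mathcal G$ let $p:=\#\{j:\xi_j>s\}$.
By regularity and \eqref{e-N2}, $cq^{30}\le p\le Cq^{30}$. Write
$m'-m=rp+r'$ with $0\le r'<p$, and define
\[ T\lambda:=\lambda+r1^p+r'1^1 . \]
The scaled shift $\tau:=rN^{-1/3}$ satisfies $|\tau|\le Cq^{-14}<D/2$. Hence
$T\lambda$ is a partition of $m'$, and it again has exactly $p$ particles above
the level $s$. So $p,r,r'$ can be recovered from $T\lambda$, and $T$ is
injective. The modified rows are longer than $N$ both before and after, so the
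first $K$ columns do not change. Therefore
\begin{equation}\label{e-disp}
  \|\Xi(T\lambda)-\Xi(\lambda)\|_\infty\le|\tau|+pN^{-1/3}\le1/q .
\end{equation}

\emph{Step 3: the weight.} For $|\theta|\le D$ let
$\ell(\theta):=\sum_{i\le p}\log\Pi_p(x_i+\theta N^{1/3})$. Since
$\xi_p-\xi_{p+1}\ge2D$, Lemma \ref{lem-alg} (ii) gives
\[ |\ell''(\theta)|\le4\sum_{i\le p<j}(\xi_i-\xi_j)^{-2}. \]
The pairs with $j-i<4q$ contribute at most $Cq^2D^{-2}=Cq^{24}$. Consider a
pair with $k:=j-i\ge4q$, and put $\delta:=\xi_i-\xi_j$. Since $\xi_j<s<\xi_i$,
we have $|\xi_j|\le|s|+\delta$. Hence \eqref{e-count} and \eqref{e-N1} give
$k\le2q+C\delta(q^{10}+\delta^{1/2})$, and so
$\delta^{-2}\le C(q^{20}k^{-2}+k^{-4/3})$. At most $\min(k,p)$ pairs have a
given $k$. These pairs thus contribute at most
$C(q^{20}\log p+p^{2/3})\le Cq^{21}$, and altogether
\begin{equation}\label{e-second}
  |\ell''(\theta)|\le Cq^{24},\qquad|\theta|\le D.
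\end{equation}

When $\theta N^{1/3}$ is an integer, $\lambda+\theta N^{1/3}1^p$ is a
partition, and by Lemma \ref{lem-alg} (i) its weight is
$e^{\ell(\theta)-\ell(0)}w(\lambda)$. Choose such a value
$\theta_0\in[D/2,D]$. As $\lambda$ is good,
$\ell(\pm\theta_0)-\ell(0)\le q^2$. Taylor's formula and \eqref{e-second} then
give $\pm\theta_0\ell'(0)\le Cq^2$, so $|\ell'(0)|\le Cq^{13}$. It follows that
\[ |\ell(\tau)-\ell(0)|\le Cq^{13}|\tau|+Cq^{24}\tau^2\le C/q . \]

It remains to add $r'$ boxes to the first row. Apply Lemma \ref{lem-alg} (i)
with $J$ in place of $p$; the function $\Pi_J$ has not changed, since $p<J$.
The Vandermonde factor can only increase. The first particle stays in
$|u|\le4\eta$, where $|f_J|\le Cq^{17}$ by Proposition \ref{prop-force}. So
$\log\Pi_J(x_1)$ changes by at most $Cq^{17}pN^{-1/3}\le1/q$. We conclude that
\begin{equation}\label{e-weight}
  w(T\lambda)^\beta\ge(1-C/q)\,w(\lambda)^\beta,\qquad\lambda\in\mathcal G.
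\end{equation}

\emph{Step 4.} Summing \eqref{e-weight} over $\mathcal G$ gives
$\PP(Y_{m'})\ge(1-C/q)\PP(Y_m)$. Exchanging $m$ and $m'$ proves the first
claim. Then \eqref{e-weight} gives
$M_{m'}^\beta(T\lambda)\ge(1-C/q)M_m^\beta(\lambda)$ on $\mathcal G$, and the
second claim follows from (L4), \eqref{e-disp} and (L3).
\end{proof}

\begin{lem}\label{lem-window}
Let $\mathcal U$ be a set of partitions which contains every good $\lambda$
with $n\le|\lambda|\le n+R$, and all of whose elements satisfy
$n-8R/q\le|\lambda|\le n+R+8R/q$. Then the law of $\Xi$ under
$\PP(\,\cdot\mid\mathcal U)$ is within $C/q$ of $\mathcal L_n$.
\end{lem}

\begin{proof}
Let $\mathcal W:=\{\lambda:n\le|\lambda|\le n+R\}$. Corollary \ref{cor-reg}
gives $\PP(\mathcal W\setminus\mathcal U)\le\PP(\mathcal W)/q$, and the first
claim of Lemma \ref{lem-dePoi} gives
$\PP(\mathcal U\setminus\mathcal W)\le C\PP(\mathcal W)/q$. So
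$\PP(\,\cdot\mid\mathcal U)$ and $\PP(\,\cdot\mid\mathcal W)$ are within $C/q$
in total variation. Under the latter, the law of $\Xi$ is a mixture of the
$\mathcal L_m$ with $n\le m\le n+R$. Now use Lemma \ref{lem-dePoi} and (L2).
\end{proof}

\section{Comparison of local gases}\label{sec-local}

\begin{defn}
For a regular configuration $x$ of either kind, let $\nu_x$ be the probability
measure on $\{\eta\ge u_1>\dots>u_K>\xi_{K+1}\}$ with density proportional to
\begin{equation}\label{e-local}
  \prod_{i<j\le K}(u_i-u_j)^\beta\prod_{i\le K}\Pi_K(2N+N^{1/3}u_i)^\beta .
\end{equation}
If $x$ comes from a partition $\lambda$, we also write $\nu_\lambda$. In that
case $\nu_\lambda^\lat$ denotes the probability measure with weights
\eqref{e-local} on the points of the same region for which all
$2N+N^{1/3}u_i$ lie in $\Z'$.
\end{defn}

We use the Holley--Preston inequality \cite{Pr} in the form of
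\cite[Theorem 2.2]{KR}. If two probability densities on $\R^K$ satisfy
\begin{equation}\label{e-holley}
  p_1(u\wedge v)\,p_2(u\vee v)\ge p_1(u)\,p_2(v)\qquad\text{for all }u,v,
\end{equation}
where $\wedge$ and $\vee$ are the coordinatewise minimum and maximum, then
$\int\psi p_1\le\int\psi p_2$ for every bounded measurable $\psi$ which is
nondecreasing in each coordinate.

\begin{lem}[Monotonicity]\label{lem-mono}
Any two regular configurations $x,\tilde x$, of the same or of different
kinds, satisfy $\dL(\nu_x,\nu_{\tilde x})\le1/q$.
\end{lem}

\begin{proof}
Put $\delta:=1/q$. Let $p_1$ be the density of $\nu_x$, and $p_2$ that of
$\nu_{\tilde x}$ translated by $\delta\mathbf 1$. Since $x$ and $\tilde x$ can
be exchanged, it is enough to prove \eqref{e-holley}. Write
\[
  p_k(u)=\prod_{i<j}(u_i-u_j)_+^\beta\prod_iQ_k(u_i),\qquad k=1,2,
\]
where $Q_1$ is positive exactly on $(\xi_{K+1},\eta]$, and $Q_2$ exactly on
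$(\tilde\xi_{K+1}+\delta,\eta+\delta]$. We check \eqref{e-holley} factor by
factor.

The numbers $u_i\wedge v_i-u_j\wedge v_j$ and $u_i\vee v_i-u_j\vee v_j$ lie
between $u_i-u_j$ and $v_i-v_j$, and the two pairs have the same sum. So if
the second pair is positive, the first pair is positive and its product is at
least as large. This handles the interaction.

It remains to show that $Q_1(u\wedge v)Q_2(u\vee v)\ge Q_1(u)Q_2(v)$ for real
$u,v$. This is trivial unless $\tilde\xi_{K+1}+\delta<v<u\le\eta$. By
\eqref{e-pos},
\begin{equation}\label{e-close}
  |\xi_j-\tilde\xi_j|\le CqK^{-1/3}\le\delta/2,\qquad K<j\le J .
\end{equation}
So both $Q_k$ are positive on $(\tilde\xi_{K+1}+\delta,\eta]$, and it suffices
to show that $Q_2/Q_1$ increases there. Its logarithmic derivative is $\beta$
times
\[
  \tilde f_K(u-\delta)-f_K(u)=\sum_{K<j\le J}
  \frac{\delta+\tilde\xi_j-\xi_j}{(u-\delta-\tilde\xi_j)(u-\xi_j)}
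  +\tilde f_J(u-\delta)-f_J(u).
\]
By \eqref{e-close} every term of the sum is positive. By \eqref{e-pos} each
term with $j\le2K$ is at least $c\delta/\eta^2$, so the sum is at least
$cK\delta/\eta^2=cq^{-4}$. By \eqref{e-force} and \eqref{e-wall}, the remaining
difference is $O(q^{-5})$. Hence the derivative is positive.
\end{proof}

The next lemma removes the lattice. We only ever round the gaps upward, so no
estimate on the probability of small gaps is needed.

\begin{lem}\label{lem-lat}
Every regular partition $\lambda$ satisfies
$\dL(\nu_\lambda^\lat,\nu_\lambda)\le C/q$.
\end{lem}

\begin{proof}
Use as coordinates the gaps $g_i:=N^{1/3}(u_i-u_{i+1})$, $1\le i\le K$, where
$u_{K+1}:=\xi_{K+1}$. Let
\[
  S(h):=\Bigl\{g\in(0,\infty)^K:\sum g_i\le h\Bigr\},\qquad
  H:=N^{1/3}(\eta-\xi_{K+1})\ge q^{72}.
\]
Then $\nu_\lambda$ lives on $S(H)$, and $\nu_\lambda^\lat$ on $S(H)\cap\Z^K$.
Both have the weight $\omega=\omega_1\omega_2$, where
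\[
  \omega_1:=\prod_{i<j\le K}(u_i-u_j)^\beta\prod_{i\le K<j\le J}(u_i-\xi_j)^\beta,
  \qquad \omega_2:=\prod_{i\le K}\Pi_J(2N+N^{1/3}u_i)^\beta .
\]
We use two properties of this weight on $S(H+K)$.
\begin{enumerate}
\item[(a)] $\omega_1^{1/\beta}$ is a product of at most $KJ$ affine functions
of $g$, with nonnegative coefficients and constant terms. So $\omega_1$ is
increasing in each $g_i$, and
$\omega_1(\theta g)\ge\theta^{\beta KJ}\omega_1(g)$ for $0<\theta\le1$.
\item[(b)] If each $u_i$ changes by at most $2KN^{-1/3}$, then $\log\omega_2$
changes by at most $CK^2N^{-1/3}q^{17}\le1/q$, by Proposition
\ref{prop-force}.
\end{enumerate}

Let $Z(h):=\int_{S(h)}\omega$ and $Z^\lat:=\sum_{S(H)\cap\Z^K}\omega$. Dilate
by $\theta=(H-K)/(H+K)$. Since $KJ(1-\theta)\le2q^{-4}$, (a) and (b) give
\begin{equation}\label{e-dilate}
  Z(H+K)\le(1+C/q)\,Z(H-K).
\end{equation}
The cubes $l+[0,1)^K$, $l\in S(H)\cap\Z^K$, are disjoint subsets of $S(H+K)$.
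So (a), (b) and \eqref{e-dilate} give
\[ Z^\lat\le(1+C/q)\,Z(H). \]
Now let $T$ round each coordinate up to an integer. It maps $S(H-K)$ into
$S(H)\cap\Z^K$, and moves each $u_i$ by at most $KN^{-1/3}\le1/q$. For
$l\in S(H)\cap\Z^K$, (a) and (b) give
\[
  \nu_\lambda\{g\in S(H-K):Tg=l\}\le e^{1/q}\frac{\omega(l)}{Z(H)}
  \le(1+C/q)\,\nu_\lambda^\lat(l).
\]
Finally $\nu_\lambda(S(H-K))\ge1-C/q$ by \eqref{e-dilate}. The lemma follows
from (L4) and (L3).
\end{proof}

\begin{cor}\label{cor-local}
Every regular partition $\lambda$ satisfies
$\dL(\nu_\lambda^\lat,G_{N,K})\le C/q$.
\end{cor}

\begin{proof}
In the ensemble \eqref{e-gauss}, let $\mathcal E$ be the event that
$\zeta_1\le\eta$ and that the conditional probability of regularity given
$y_{K+1},\dots,y_N$ is positive. Up to a null set, $\mathcal E$ contains all
regular configurations, so $\Prob(\mathcal E)\ge1-1/q$. Given $\mathcal E$,
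the law of $(\zeta_1,\dots,\zeta_K)$ is a mixture of measures $\nu_y$ with $y$
regular. By Lemma \ref{lem-mono} and (L2) it is within $1/q$ of $\nu_\lambda$.
Now use (L3) and Lemma \ref{lem-lat}.
\end{proof}

\section{Proofs of Theorems \ref{thm-main}, \ref{thm-mom}, \ref{thm-comp} and
\ref{thm-shape}}\label{sec-pf}

Theorem \ref{thm-shape} is Proposition \ref{prop-rigid} (i), (ii) with $m=n$.
Theorem \ref{thm-main} follows from Theorem \ref{thm-comp} and Lemma
\ref{lem-gauss} (i). We prove the other two.

\begin{proof}[{\bf Proof of Theorem \ref{thm-comp}}]
Let $\mu$ be a good partition with $n\le|\mu|\le n+R$. By regularity it has
$\kappa\ge cN>K$ positive particles. A partition with $\kappa$ positive
particles is specified by two arbitrary strictly decreasing sequences
$(x_j)_{j\le\kappa}$ and $(x_j^t)_{j\le\kappa}$ of positive elements of $\Z'$.
Let the \emph{block} $\mathcal B(\mu)$ consist of those such partitions for
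which $\xi_1,\xi_1^t\le\eta$, and $x_j,x_j^t$ have the same values as in $\mu$
for $K<j\le\kappa$. Then $\mu\in\mathcal B(\mu)$, and two blocks are equal or
disjoint. By \eqref{e-wall} and Lemma \ref{lem-alg} (iv), the sizes in
$\mathcal B(\mu)$ differ from $|\mu|$ by at most $8K\eta N^{1/3}=8R/q$. So
Lemma \ref{lem-window} applies to the union $\mathcal U$ of all these blocks.

The map $\Xi$ identifies $\mathcal B(\mu)$ with the support of
$\nu_\mu^\lat\otimes\nu_{\mu^t}^\lat$. By Lemma \ref{lem-alg} (iv), on this
block
\[
  w(\lambda)^\beta=W_1(x_1,\dots,x_K)\,W_2(x_1^t,\dots,x_K^t)
  \prod_{i,j\le K}\Bigl(\frac{4N}{x_i+x_j^t}\Bigr)^\beta
\]
for some functions $W_1,W_2$. The last product is
$1+O(K^2\eta N^{-2/3})=1+O(1/q)$. If we fix $x_1^t,\dots,x_K^t$ at their
values in $\mu$, then all the particles $x_j$ with $j>K$ are those of $\mu$,
and $w^\beta$ is proportional to $\nu_\mu^\lat$ by Lemma \ref{lem-alg} (i).
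Hence $W_1$ is proportional to $\nu_\mu^\lat$ up to a factor $1+O(1/q)$. The
same holds for $W_2$ and $\nu_{\mu^t}^\lat$. So the law of $\Xi$ under
$\PP(\,\cdot\mid\mathcal B(\mu))$ is within $C/q$ of
$\nu_\mu^\lat\otimes\nu_{\mu^t}^\lat$ in total variation. By Corollary
\ref{cor-local} and (L1), it is within $C/q$ of $G_{N,K}\otimes G_{N,K}$ in
the L\'evy distance.

Averaging over the blocks by (L2), and using Lemma \ref{lem-window}, we obtain
\[ \dL(\mathcal L_n,\,G_{N,K}\otimes G_{N,K})\le C/q . \]
For good $\lambda\in Y_n$ and $j\le K$ we have
$\chi_j=\xi_j(1+O(1/N))+O(KN^{-1/3})=\xi_j+O(1/q)$, and likewise for the
columns. Since $K\ge n^{1/50}$ and $q\ge cn^{1/400}$, the theorem follows from
Corollary \ref{cor-reg}, (L3) and (L1).
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm-mom}}]
Fix $j$ and $r\ge1$; in this proof the constants may depend on them. By
Theorem \ref{thm-comp} and Lemma \ref{lem-gauss} (iii),
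\[ M_n^\beta(|\chi_j|>u)\le Ce^{-cu}+Cn^{-1/400},\qquad u\ge0 . \]
On the event of Proposition \ref{prop-rigid} we have $\xi_j\le C\log^2N$ and
$\cN(-\xi_j)\le j+C\log^4N$. By \eqref{e-N2} this implies
$|\chi_j|\le\log^3N$. Since $|\chi_j|\le2n$ always,
\[
  \Exp|\chi_j|^r\le C+Cn^{-1/400}\log^{3r}N+(2n)^re^{-\log^3N},
\]
which is bounded in $n$. The same bound holds for $\chi_j^t$. By H\"older's
inequality every monomial in these variables is uniformly integrable, and the
result follows from Theorem \ref{thm-main}.
\end{proof}

\section{Potential-theoretic analysis of the weight}\label{sec-pot}

We now prove Propositions \ref{prop-rigid} and \ref{prop-force}. Nothing from
Sections \ref{sec-dePoi}--\ref{sec-pf} is used.

\subsection{The potential of a diagram}

The \emph{cell} of $y\in\Z'$ is the interval $[y-\frac12,y+\frac12]$. Let
$\sigma$ be the indicator function of the union of the cells of the particles
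of $\lambda$. For the empty partition it is
$\sigma_\emptyset=1_{(-\infty,0]}$. The function $\sigma-\sigma_\emptyset$ is
supported in $[-\lambda_1^t,\lambda_1]$, and has integral $0$ and first moment
$|\lambda|$. The function $\rho-\sigma_\emptyset$ is odd and supported in
$[-2N,2N]$, and off this interval
\begin{equation}\label{e-cauchy}
  \int\frac{(\rho-\sigma_\emptyset)(s)}{z-s}\,ds
  =-\log\frac{1+\sqrt{1-4N^2/z^2}}2 .
\end{equation}
Indeed, both sides vanish at infinity, have the same jump across the interval,
and have at worst logarithmic singularities. Expanding at infinity shows that
the first moment of $\rho-\sigma_\emptyset$ is $N^2$. Taking real parts on the
real axis and integrating from $0$ gives
\begin{equation}\label{e-refpot}
  \int\log|x-s|\,(\rho-\sigma_\emptyset)(s)\,ds=x\log\frac{|x|}N-x+\phi(x),
\end{equation}
where
\[ \phi(x):=-\int_0^x\arccosh\Bigl(\max\Bigl(1,\frac{|s|}{2N}\Bigr)\Bigr)ds . \]
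The function $\phi$ is nonincreasing and vanishes on $[-2N,2N]$.

Define the potential
\[ v(z):=\int\log|z-s|\,(\sigma-\rho)(s)\,ds . \]
Since $\sigma-\rho$ is bounded, compactly supported and of integral zero, $v$
is continuous on the Riemann sphere, harmonic near $\infty$, and
$v(\infty)=0$. Write $\|v\|$ for its supremum norm.

\begin{lem}\label{lem-move}
For every partition $\lambda$, particle $a$ and hole $b$,
\[
  \log\frac{w(\lambda^{a\to b})}{w(\lambda)}
  =(v+\phi)(b)-(v+\phi)(a)-\log|b-a|+O(1).
\]
\end{lem}

\begin{proof}
For $y\in\Z'$ let $\Phi_\lambda(y)$ be $\log|\Pi_0(y)|$ if $y$ is a hole, and
$\log|\Pi_0'(y)|$ if $y$ is a particle. By Lemma \ref{lem-alg} (iii), it is
enough to show that $\Phi_\lambda=v+\phi+O(1)$ on $\Z'$. From \eqref{e-Pi},
\begin{equation}\label{e-ratio}
  \Pi_0(z)=\frac{N^z}{\Gamma(z+\frac12)}
  \prod_{s\in\Z'}(z-s)^{(\sigma-\sigma_\emptyset)(s)} .
\end{equation}
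Therefore
\begin{align*}
  \Phi_\lambda(y)-\Phi_\emptyset(y)
  &=\sum_{s\in\Z',\,s\ne y}(\sigma-\sigma_\emptyset)(s)\log|y-s|\\
  &=\int\log|y-s|\,(\sigma-\sigma_\emptyset)(s)\,ds+O(1),
\end{align*}
because the error of the midpoint rule is $O(|y-s|^{-2})$ on the cell of
$s\ne y$, and the cell of $y$ contributes $O(1)$. The derivative of $1/\Gamma$
at $-k$ has modulus $k!$, so by Stirling's formula
\[
  \Phi_\emptyset(y)=y\log N-\operatorname{sgn}(y)\log\Gamma(|y|+\tfrac12)
  =y-y\log\frac{|y|}N+O(1).
\]
Adding these two formulae and using \eqref{e-refpot} gives the claim.
\end{proof}

\subsection{The maximum principle}

\begin{defn}
A partition $\lambda$ is \emph{$A$-stable} if $|\lambda|\le N^3$, and
$w(\lambda^{a\to b})\le e^Aw(\lambda)$ for all particles $a$ and holes $b$ in
$[-N^3,N^3]$.
\end{defn}

This property is invariant under transposition. Let $T$ be any injection from
a set of partitions into the set of all partitions. Then
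\begin{equation}\label{e-markov}
  \PP\bigl(w(T\lambda)>e^Aw(\lambda)\bigr)
  \le e^{-\beta A}\sum_\lambda\PP(T\lambda)\le e^{-\beta A},
\end{equation}
where $\lambda$ ranges over the domain of $T$. For fixed $a$ and $b$, the map
$\lambda\mapsto\lambda^{a\to b}$ is such an injection. With \eqref{e-apriori}
this gives
\begin{equation}\label{e-stable}
  \PP(\lambda\text{ is not $A$-stable})\le e^{-N^3}+4N^6e^{-\beta A}.
\end{equation}

\begin{lem}\label{lem-max}
Let $\log N\le A\le\log^4N$, and let $\lambda$ be $A$-stable. Then
\begin{enumerate}
\item[(i)] $\|v\|\le CA$;
\item[(ii)] $x_1,x_1^t\le2N+CN^{1/3}A^{2/3}$;
\item[(iii)] $\sup_x|\#\{j:x_j>x\}-\int_x^\infty\rho|\le CA\log N$;
\item[(iv)] $\bigl||\lambda|-N^2\bigr|\le CNA$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $S_+$ and $S_-$ be the supports of the positive and negative parts of
$\sigma-\rho$. They are nonempty compact subsets of $[-N^3,N^3]$. Recall that
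$0\le\rho\le1$, that $\rho=0$ on $[2N,\infty)$, and that $\rho=1$ on
$(-\infty,-2N]$. Hence $S_-$ is covered by the cells of holes in $(-N^3,2N)$,
and $S_+$ by the cells of particles in $(-2N,N^3)$.

On the Riemann sphere, $v$ is subharmonic off $S_-$ and superharmonic off
$S_+$. So its maximum is attained in the cell of a hole $b\in(-N^3,2N)$, and
its minimum in the cell of a particle $a\in(-2N,N^3)$. In particular
$\phi(b)\ge0\ge\phi(a)$. For $x,y\in[-N^3,N^3]$ with $|x-y|\le1$,
\[
  |v(x)-v(y)|\le\int_{-N^3}^{N^3}\bigl|\log|x-s|-\log|y-s|\bigr|\,ds\le C\log N .
\]
By Lemma \ref{lem-move} and stability we obtain
\[ \max v-\min v\le(v+\phi)(b)-(v+\phi)(a)+C\log N\le CA . \]
Since $v(\infty)=0$, this proves (i).

(ii) Suppose $x_1>2N$. Apply Lemma \ref{lem-move} with $a=x_1$ and
$b=-x_1^t<0$. As $\phi(b)\ge0$, stability and (i) give $-\phi(x_1)\le CA$. But
$-\phi$ is nondecreasing, and $-\phi(2N+u)\ge cu^{3/2}N^{-1/2}$ for
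$0\le u\le N$. This gives the bound for $x_1$, and the bound for $x_1^t$
follows by transposition.

(iii) Let $h(x):=\int_x^\infty(\sigma-\rho)$. It differs by at most $1$ from
the quantity to be estimated. It is $1$-Lipschitz, and by (ii) it is supported
in $[-3N,3N]$; so $|h|\le3N$. The function
\[ \Psi(z):=-\int\frac{h(s)}{z-s}\,ds \]
is analytic off $[-3N,3N]$, and an integration by parts shows that
$\operatorname{Re}\Psi=v$. The gradient estimate for harmonic functions gives
$|\Psi'(x+iy)|\le2\|v\|/y$ for $y>0$. Also $|\Psi(x+iN^2)|\le18$. Integrating
over $1\le y\le N^2$, we find $|\Psi(x+i)|\le CA\log N$. On the other hand,
$|h(s)-h(x)|\le\min(|s-x|,6N)$, so
\[
  \operatorname{Im}\Psi(x+i)=\int\frac{h(s)}{(x-s)^2+1}\,ds=\pi h(x)+O(\log N).
\]
This proves (iii).

(iv) We have $\int h=\int s(\sigma-\rho)(s)\,ds=|\lambda|-N^2$. The Laurent
series of $\Psi$ in $|z|>3N$ has real coefficients and begins with
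$-z^{-1}\int h$. Hence
\[
  \int_0^{2\pi}v(4Ne^{i\theta})\cos\theta\,d\theta=-\frac{\pi(|\lambda|-N^2)}{4N},
\]
and (iv) follows from (i).
\end{proof}

\subsection{Proof of Proposition \ref{prop-rigid}}

To pass from $\PP$ to $M_m^\beta$, a rough lower bound on $\PP(Y_m)$ is enough.

\begin{lem}\label{lem-size}
If $|m-N^2|\le3N$, then $\PP(Y_m)\ge e^{-C\log^3N}$.
\end{lem}

\begin{proof}
Take $A=(1+7/\beta)\log N$. By \eqref{e-stable}, the $A$-stable partitions
have probability at least $\frac12$. We transform each of them into an element
of $Y_m$ by moves of two types:
\begin{itemize}
\item move a particle in $[N/2,N]$ to a hole in $[-N,-N/2]$;
\item for a prescribed integer $r\in[N/3,N]$, move a particle $a\in(-N,0)$ to
a hole at $a+r$.
\end{itemize}
Both are available in any partition whose counting function is everywhere
within $\sqrt N$ of $\int_x^\infty\rho$. For the first type this holds because
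$\frac13\le\rho\le\frac23$ on $[-N,N]$. For the second, note that
$\rho(s)-\rho(s+r)\ge1/(6\pi)$ for $s\in(-N,0)$. So $(-N,0)$ contains more
particles than $(-N+r,r)$, and $a+r$ is a hole for one of them.

Let $\lambda$ be $A$-stable. By Lemma \ref{lem-max} (iv),
$\bigl||\lambda|-m\bigr|\le CN\log N$. A move of the first type lowers the
size by an amount between $N$ and $2N$. Apply such moves until the size is at
most $m-N$. The deficit then lies in $[N,CN\log N]$, so it is a sum of at most
$C\log N$ integers in $[N/3,N]$. Moves of the second type with these values of
$r$ bring the size to exactly $m$.

There are at most $C\log N$ moves. Each changes the counting function by at
most $1$, so by Lemma \ref{lem-max} (iii) they all remain available. Each
changes $v$ by the difference of the potentials of two cells in $[-N,N]$, which
is $O(\log N)$ uniformly on the sphere. So $\|v\|\le C\log^2N$ throughout. As
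$\phi=0$ on $[-N,N]$, Lemma \ref{lem-move} shows that each move lowers $\log w$
by at most $C\log^2N$. The final partition therefore has weight at least
$e^{-C\log^3N}w(\lambda)$. It arises from at most $(CN^2)^{C\log N}$ initial
partitions, since $\lambda$ is determined by the final partition and the list
of moves. Summing over $\lambda$ proves the lemma.
\end{proof}

Now let $A=C_1\log^3N$. Apply \eqref{e-stable}, and apply \eqref{e-markov} to
the at most $3N^2$ injections $\lambda\mapsto\lambda+r1^p$ with $1\le p\le N$
and $|r|\le N$. Outside a set of $\PP$-probability at most
$e^{-N^3}+7N^6e^{-\beta A}$, the partition $\lambda$ is $A$-stable and
satisfies part (iii) of the proposition. By Lemma \ref{lem-size}, the
exceptional set has $M_m^\beta$-probability at most $e^{-\log^3N}$ once
$C_1=C_1(\beta)$ is large enough. Parts (i) and (ii) follow from Lemma
\ref{lem-max} (iii) and (ii). \qed

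\subsection{Proof of Proposition \ref{prop-force}}

Consider a regular configuration of either kind. For $j\ge2q+2$,
\eqref{e-count} gives $j/2\le\cN(-\xi_j)\le2j$. By \eqref{e-N1},
\begin{equation}\label{e-far}
  \xi_j\le-cj^{2/3},\qquad j\ge2q+2 .
\end{equation}
If also $j\le J$, then \eqref{e-N2} gives first $-\xi_j\le Cj^{2/3}$, and then
\[ \tfrac2{3\pi}(-\xi_j)^{3/2}=j+O(q+j^{5/3}N^{-2/3})=j+O(q). \]
This is \eqref{e-pos} for such $j$. For $j<2q+2$ we have
$-Cq^{2/3}\le\xi_{2q+2}\le\xi_j\le q^{2/3}$, which again gives \eqref{e-pos}.

For \eqref{e-force}, we first evaluate $f_0(\eta)$. Let $z:=2N+N^{1/3}\eta$.
In the case of a partition, take the logarithmic derivative of
\eqref{e-ratio}. Using $(\Gamma'/\Gamma)(z+\frac12)=\log z+O(z^{-2})$, the
midpoint rule and \eqref{e-cauchy}, we obtain
\begin{align*}
  \frac{\Pi_0'(z)}{\Pi_0(z)}
  &=\log\frac Nz+\int\frac{(\sigma-\sigma_\emptyset)(s)}{z-s}\,ds+O(N^{-2/3})\\
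  &=-\arccosh\frac z{2N}+\int\frac{h(s)}{(z-s)^2}\,ds+O(N^{-2/3}),
\end{align*}
where $h(x)=\int_x^\infty(\sigma-\rho)$. In the Gaussian case, the Cauchy
transform of the semicircle law gives
\[
  \frac{\Pi_0'(z)}{\Pi_0(z)}
  =-\frac{\sqrt{z^2-4N^2}}{2N}+\int\frac{h(s)}{(z-s)^2}\,ds,
\]
where now $h(x)=\#\{j:x_j>x\}-\int_x^\infty\rho_G$. In both cases regularity
implies that $|h|\le q+1$, and that $h(s)=0$ for $s>2N+N^{1/3}\eta/2$.
Multiplying by $N^{1/3}$ and expanding the explicit terms, we find in both
cases
\[ f_0(\eta)=-\sqrt\eta+O(q/\eta). \]

Next, $f_J(\eta)=f_0(\eta)-\sum_{j\le J}(\eta-\xi_j)^{-1}$. By \eqref{e-pos},
$\eta-\xi_j\ge\frac12(\eta+\alpha_j)$ for $j\le J$, and
\[
  \sum_{j\le J}\Bigl|\frac1{\eta-\xi_j}-\frac1{\eta+\alpha_j}\Bigr|
  \le Cq\sum_{j\ge1}\frac{j^{-1/3}}{(\eta+\alpha_j)^2}\le\frac{Cq}\eta .
\]
Since $q/\eta=q^{-5}$, we have $f_J(\eta)=f_*+O(q^{-5})$ with
\[
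  f_*:=-\sqrt\eta-\sum_{j\le J}\frac1{\eta+\alpha_j},\qquad
  |f_*|\le CJ^{1/3}\le Cq^{17}.
\]
Finally, let $|u|\le4\eta$. By Lemma \ref{lem-alg} (ii), or by direct
differentiation in the Gaussian case, and by \eqref{e-far},
\[ |f_J'(u)|\le\sum_{j>J}(u-\xi_j)^{-2}+N^{-1/3}\le CJ^{-1/3}. \]
Hence $|f_J(u)-f_J(\eta)|\le C\eta J^{-1/3}\le Cq^{-10}$, and \eqref{e-force}
follows. \qed

\end{document}
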